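\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsfonts,latexsym}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newcommand{\Z}{{\mathbb Z}}\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}\newcommand{\PP}{{\mathbb P}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\cA}{{\mathcal A}}\newcommand{\cC}{{\mathcal C}}
\newcommand{\cP}{{\mathcal P}}\newcommand{\cM}{{\mathcal M}}
\newcommand{\ba}{{\boldsymbol a}}\newcommand{\bb}{{\boldsymbol b}}
\newcommand{\be}{{\boldsymbol e}}
\newcommand{\eps}{{\varepsilon}}
\newcommand{\QI}{\operatorname{QI}}\newcommand{\AR}{\operatorname{AR}}
\newcommand{\Rot}{\operatorname{Rot}}\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Log}{\operatorname{Log}}\newcommand{\Arg}{\operatorname{Arg}}
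\newcommand{\Rea}{\operatorname{Re}}\newcommand{\Ima}{\operatorname{Im}}
\newcommand{\Rem}{\operatorname{Rem}}
\newcommand{\proofend}{\hfill$\Box$\bigskip}

\begin{document}

\title{Quantum index, real curves inscribed in a cubic,\\
and Betti numbers of moduli of sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We compute refined real enumerative invariants of the projective plane relative to a smooth
cubic. We count oriented real rational curves of degree $2d$ that meet the cubic at one given
primitive point and whose real branch lies inside the oval of the cubic. The Welschinger count of
those having Itenberg--Shustin quantum index $2d^2-4i>0$ is shown to be
$b_0+b_2+\dots+b_{2i}$, where $b_j$ are the Betti numbers of Le Potier's moduli space of
one-dimensional sheaves of degree $d$. This is a non-toric counterpart of Mikhalkin's theorem on
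the quantum index, with the refined Donaldson--Thomas invariants of local $\PP^2$ in place of the
Block--G\"ottsche polynomials.
\end{abstract}

\medskip

{\bf MSC-2020 classification:} Primary 14N10, Secondary 14P25, 14N35, 14D20

\section{Introduction}

This paper deals with refined enumeration of real rational curves relative to a smooth
anti-canonical divisor. The real branch of such a curve cuts its normalization into two discs,
called {\it halves}. A curve with a chosen half is said to be {\it oriented}.

G. Mikhalkin \cite{Mi} attached a {\it quantum index} to oriented real curves on toric surfaces.
He counted, with signs in the manner of J.-Y. Welschinger \cite{We}, the rational curves that have
a given quantum index and satisfy point conditions on the toric boundary. He proved that this
number is an invariant, and he identified it: up to an elementary factor, its generating function
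is a Block--G\"ottsche polynomial \cite{BG}. T. Blomme \cite{Bl} extended the computation to
non-real boundary points, and I. Itenberg and E. Shustin \cite{IS1} considered curves of genus $1$
and $2$.

Recently, Itenberg and Shustin \cite{IS2} used Arnold--Rokhlin surfaces to define a quantum index
relative to a {\it smooth} anti-canonical curve on a del Pezzo surface, and announced that it leads
to new refined invariants. This raises the question of the second half of Mikhalkin's theorem: what
do such invariants compute? We are not aware of an answer in the literature for any non-toric pair.

In the present paper, we give the answer for the plane and curves of maximal tangency. Let $E$ be a
smooth real cubic with an oval, and let $d\ge1$ and $\chi$ be coprime integers. The fraction
$\chi/d$ determines a torsion point of the oval. We count oriented real rational curves of degree
$2d$ that meet $E$ only at this point and whose real branch lies inside the oval.
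Theorem \ref{th-main} states that, for $i<d^2/2$,
$$
\left\{\begin{array}{c}\text{signed number of the curves}\\
\text{of quantum index }2d^2-4i\end{array}\right\}
=b_0(M_{d,\chi})+b_2(M_{d,\chi})+\dots+b_{2i}(M_{d,\chi}).
$$
Here $M_{d,\chi}$ is the moduli space of stable one-dimensional sheaves on $\PP^2$ of degree $d$ and
Euler characteristic $\chi$. It is smooth and projective of dimension $d^2+1$ (see \cite{LP}), and it
has no odd cohomology. The right-hand side is the $2i$-th Betti number of the corresponding moduli
stack, so the quantum index plays the role of a cohomological degree. The real counts determine all
the Betti numbers of $M_{d,\chi}$, that is, the refined Donaldson--Thomas invariants of local $\PP^2$
in these classes. By \cite{Bo2,MS}, they then determine the maximal tangency Gromov--Witten
invariants of $(\PP^2,E)$ with a $\lambda_g$-insertion in every genus.

Complex curves of maximal tangency to a cubic were studied by N. Takahashi \cite{Ta}. Their relation
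to $M_{d,\chi}$ was established by P. Bousseau \cite{Bo1,Bo2}, who used a tropical correspondence due
to T. Gr\"afnitz \cite{Gr}. Our only input on sheaves is Bousseau's description of their Betti numbers
by a scattering diagram. The degeneration of the cubic and its unfolding follow \cite{Gr}, although
we work with explicit holomorphic charts instead of logarithmic stable maps. Denominators similar to
those of Proposition \ref{prop-toric} already appear in \cite{Bl}.

The text has the following structure. Section \ref{sec-main} contains the main statement and the
proof that the count does not depend on the cubic. In Section \ref{sec-trees}, Bousseau's theorem is
rewritten as a sum over trees. Section \ref{sec-toric} counts holomorphic discs in toric surfaces by
moving their punctures to the boundary one at a time. In Section \ref{sec-deg}, the problem for the
cubic is deformed into the toric one, which completes the proof.

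\section{Theorem on Betti numbers}\label{sec-main}

\subsection{Main statement}

In suitable real coordinates, any smooth real cubic with two real branches is
$$E=E_s=\{X_0X_1X_2=s(X_0^3+X_1^3+X_2^3)\},\qquad 0<s<1/3 .$$
Let $B_1$ be its non-contractible branch, $B_2$ its oval, and $\Delta\subset\PP^2_\R$ the open disc
bounded by $B_2$. Choose a half $E_+$ of $E$, and denote the other one by $E_-$. Orient $B_1$ and
$B_2$ as the boundary of $E_+$, and orient $\Delta$ so that $\partial\Delta=B_2$.

Let $p_0\in B_2$ be the point with $X_0=X_1>X_2>0$. Integrating a suitably normalized holomorphic
differential from $p_0$ in the direction of growing $X_1/X_0$, we identify $B_2$ with $\R/3\Z$. The
point with coordinate $x$ is denoted by $p_x$. Let $\HH$ be the upper half-plane, and let $G$ be the
group of increasing affine transformations of $\R$.

\begin{definition}
An inscribed curve of degree $2d$ is a real holomorphic map $f:\PP^1\to\PP^2$, taken up to the action
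of $G$, such that $f^*E=6d\cdot\infty$ and $f(\R)\subset\Delta$. It is oriented by the half $\HH$.
\end{definition}

The {\it Arnold--Rokhlin cycle} $\AR(f)$ is the sum of $f(\overline\HH)$ and a $2$-chain in
$\overline\Delta$ with the opposite boundary. It lies in $\PP^2\setminus B_1$ and has degree $d$. The
chain $\cC=4\Delta+2(E_--E_+)$ is conjugation-invariant, and $\partial\cC=-4B_1$. Put
\begin{equation}\label{eq-qi}
\QI(f)=-\cC\circ\AR(f)=4\,(E_+-\Delta)\circ\AR(f)-6d .
\end{equation}
For nodal curves, this is the integral-valued quantum index of \cite[Section 3.3]{IS2}. Indeed, the
relative cycle used there differs from $\cC$ by a conjugation-invariant absolute cycle, and such a
cycle vanishes in $H_2(\PP^2)$. By (\ref{eq-qi}), we have $\QI(f)\equiv2d^2\bmod4$. The change of
orientation $f(t)\mapsto f(-t)$ reverses the sign of $\QI$.

An isolated inscribed curve has an integer multiplicity $W(f)$, defined in Section \ref{sec-mult}.
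For an immersed curve,
\begin{equation}\label{eq-sign}
W(f)=\eps(f)\,(-1)^{\Rot(f)-1}.
\end{equation}
Here $\Rot(f)$ is the rotation number of the real branch in $\overline\Delta$, and $\eps(f)$ is $1$ if
the orientations of this branch and of $B_2$ agree at $f(\infty)$, and $-1$ otherwise. For a nodal
curve with $e$ elliptic nodes, Whitney's formula and the genus formula give
$W(f)=(-1)^{d-1}\eps(f)(-1)^e$. Up to the factor $(-1)^{d-1}$, this is the rule $W''$ of \cite{IS2}.

\begin{theorem}\label{th-main}
Let $d\ge1$ and $\chi$ be coprime. There are finitely many inscribed curves of degree $2d$ with
$f(\infty)=p_{\chi/d}$, and each of them is birational onto its image. Denote by $W_{d,\chi}(k)$ the
sum of the multiplicities of those having quantum index $k$. Then, for every integer $i<d^2/2$,
$$W_{d,\chi}(2d^2-4i)=-W_{d,\chi}(4i-2d^2)=\sum_{0\le j\le i}b_{2j}(M_{d,\chi}).$$
\end{theorem}

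\begin{corollary}\label{cor-main}
(1) For every cubic $E_s$, each $k\equiv2d^2\bmod4$ with $0<|k|\le2d^2$ is the quantum index of an
inscribed curve of degree $2d$ touching $E_s$ at $p_{\chi/d}$.

(2) The numbers $W_{d,\chi}(k)$, $k>0$, determine all the Betti numbers of $M_{d,\chi}$.
\end{corollary}

\begin{example}{\rm
We have $M_{1,1}=\PP^2$ and $M_{2,1}=\PP^5$, while $M_{3,1}$ is the universal cubic. The Betti numbers
of $M_{4,1}$ can be found in \cite{CC}. Listing $W_{d,1}(k)$ for $k=2d^2,2d^2-4,\dots$, $k>0$, we get
$$\begin{array}{l|l}
d=1&1\\ d=2&1,\ 2\\ d=3&1,\ 3,\ 6,\ 9,\ 12\\ d=4&1,\ 3,\ 9,\ 19,\ 33,\ 48,\ 64,\ 80 .
\end{array}$$}
\end{example}

From now on, coprime $d$ and $\chi$ are fixed. We make no claim for $k=0$, where the curves may
degenerate into pairs of conjugate curves.

\subsection{Multiplicities}\label{sec-mult}

Let $S$ be a complex surface, possibly non-compact, with an anti-holomorphic involution, and let
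$D\subset S$ be a smooth real curve. Let $L$ be an oriented component of $S_\R\setminus D$ whose closure
is a contractible surface with boundary in $D$. Curves inscribed in $(S,D,L)$ are defined as above,
by the conditions $f^*D=6d\cdot\infty$ and $f(\R)\subset L$. In all the cases where we count them, the
bundle $N_f=f^*T_S(-\log D)$ has degree zero.

Pick a smooth function $u\ge0$ on $\overline L$ that vanishes to the first order along the boundary.
Each $G$-orbit contains exactly one map such that $u(f(t))=t^{-6d}(1+O(t^{-2}))$ for real
$t\to\infty$. The halves of these maps are the zeros of the Fredholm section $\bar\partial$ over the
Banach manifold of Sobolev maps with the same boundary condition, contact and normalization. Its
linearization is the $\bar\partial$-operator of $N_f$ with two jet conditions, and has index zero. An
oriented trivialization of the real part of $T_S(-\log D)$ over $\overline L$ orients the determinant
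line of this operator. Changing the trivialization along the boundary circle by a full turn reverses
the orientation (see \cite[Section 8.1]{FOOO} for both facts).

Thus, any compact open subset $Z$ of the set of inscribed curves has an Euler number $W(Z)\in\Z$: the
signed number of zeros near $Z$ of a small generic perturbation of the section. It is additive in
$Z$. It is constant in a one-parameter family of data $(S,D,L,u)$, provided that the sets $Z$ form a
compact open subset of the set of all inscribed curves of the family. For an isolated curve, put
$W(f)=W(\{f\})$.

\begin{lemma}
Formula (\ref{eq-sign}) holds for immersed curves up to one universal sign, which we absorb in the
definition of $W$.
\end{lemma}

{\bf Proof.}
The differential of $f$ embeds $T_{\PP^1}(-\infty)\simeq{\mathcal O}(1)$ in $N_f$ with quotient
${\mathcal O}(-1)$, and the extension splits over $\R$. Hence, $\bar\partial$ is onto, and its kernel is
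the Lie algebra of $G$. So $W(f)=\pm1$ depends only on the position of the trivialization with respect
to the splitting, that is, on the number $\varrho\in\frac12+\Z$ of turns made by $f'(t)$, $t\in\R$.
The sign changes when $\varrho$ changes by $1$. Let $x$ be a positive coordinate on
$\partial\overline L$. In the frame $(\partial_x,u\partial_u)$, the direction of $f'(t)$ tends to
$\mp u\partial_u$ as $t\to\pm\infty$. The half-turn that completes $\varrho$ to $\Rot(f)$ passes through
$\eps(f)\partial_x$. Therefore $\varrho=\Rot(f)-\eps(f)/2$, and
$(-1)^{\varrho-1/2}=\eps(f)(-1)^{\Rot(f)-1}$.
\proofend

\subsection{Independence of the cubic}

\begin{lemma}\label{lem-torsion}
An inscribed curve of degree $2e$ touches $E$ at a point $p_{j/e}$, $j\in\Z$.
\end{lemma}

{\bf Proof.}
Take the flex $O=(1:-1:0)$ as the origin, and write $E$ as $y^2=(x-x_1)(x-x_2)(x-x_3)$ with
$x_1<x_2<x_3$. The line $X_2=l(X_0+X_1)$ through $O$ is the flex tangent for $l=-3s$, and it is another
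tangent when $4sl^3-l+s=0$. This equation has one root below $-3s$ and two positive roots, the smaller
of which gives $p_0$. Thus $p_0=(x_1,0)$.

Put $p=f(\infty)$. A real form with divisor $f_*\PP^1$ does not change sign on
$\PP^2_\R\setminus\Delta$. Divide it by the $2e$-th power of the flex tangent and by $(x-x_1)^{3e}$.
The resulting real function on $E$ has divisor $6e(p-p_0)$ and does not change sign on $E_\R$. The
point $3e(p-p_0)$ is a $2$-torsion point of the identity component of $E_\R$. If it were non-zero, our
function would be a constant multiple of $(x-x_3)$ times a real square, and would have opposite signs
on $B_1$ and $B_2$. Hence $3e(p-p_0)=0$.
\proofend

\begin{proposition}\label{prop-inv}
The inscribed curves of degree $2d$ with $f(\infty)=p_{\chi/d}$ are birational onto their images and
finite in number. For $k\ne0$, the number $W_{d,\chi}(k)$ does not depend on $s$.
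\end{proposition}

{\bf Proof.}
Put $p=p_{\chi/d}$. A real rational curve whose real branch lies in $\overline\Delta$ has even degree.
By Lemma \ref{lem-torsion}, no inscribed curve of degree less than $2d$ touches $E$ at $p$. The
normalization of the image of $f$ is inscribed, so $f$ is birational. Suppose that complex curves with
$f^*E=6d\cdot\infty$ move in a family. Contracting the $2$-form with a simple pole along $E$ with the
velocity of the family, we get a non-zero $1$-form on $\PP^1$ with at most one simple pole. This is
impossible, which proves the finiteness.

It remains to check compactness over compact intervals of values of $s$. Consider a real stable map
that is a limit of our curves. None of its components dominates $E$. Each connected component of the
preimage of $E$ has positive intersection number with $E$ and so persists under deformation. Hence this
preimage is connected and is mapped to $p$. Since the domain is a tree, each non-constant component
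meets the preimage at exactly one point.

If a non-constant component is conjugation-invariant, that point is real, and the component is an
inscribed curve. It must have degree $2d$, and our curves converge to it. Otherwise, the real branches
shrink to $p$, and the halves converge to a curve $C$ of degree $d$ that cuts out $3d\cdot p$ on $E$.
Such curves form a connected family, which avoids $B_1$ and contains the conjugate curve
$\overline C$. Thus $\cC\circ C=\cC\circ\overline C=-\cC\circ C$, and so $k=0$.
\proofend

\section{Flow trees}\label{sec-trees}

Equip the plane with coordinates $(\xi,\eta)$ and the determinant form $\langle\cdot,\cdot\rangle$.
For $n\in\Z$, put
$$\lambda_n=\eta+3n\xi-\tfrac32n^2,\qquad\ell_n=\{\lambda_n=0\},\qquad\be_n^\pm=\pm(1,-3n).$$
The function $\lambda=\max_n\lambda_n$ is convex and equals $\lambda_n$ for $|\xi-n|\le\frac12$. The
points $\ell_n\cap\ell_{n+1}$, which have $\xi=n+\frac12$, are called {\it corners}. Put
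$\xi_0=\frac12+\frac\chi d$.

A {\it collection} $\cA$ consists of indices $i=1,\dots,r$, each having a {\it kind} $(n_i,\pm)$ and a
weight $k_i\ge1$. Let $\be_i=\be_{n_i}^\pm$ and $\ba_i=k_i\be_i$, and let $\nu_i^0$ be the value of
$\langle\be_i,\cdot\rangle$ on $\ell_{n_i}$. We always require that $\sum\ba_i=(0,3d)$. The collection
has {\it class} $(d,\chi)$ if $\sum k_i\nu_i^0=-3d\xi_0$.

A {\it flow tree} for $\cA$ is given by a vector $v\in\R^2$ and numbers
$\rho_{ij}=\rho_{ji}\in[-\infty,\infty)$ such that $\rho_{ii}=-\infty$,
$\rho_{il}\le\max(\rho_{ij},\rho_{jl})$, and $\rho_{ij}$ is finite whenever $i$ and $j$ have different
kinds. Its points are the pairs $(i,\rho)$, $\rho\in\R$, where $(i,\rho)=(j,\rho)$ for
$\rho\ge\rho_{ij}$. It is mapped to the plane by
$$h(i,\rho)=v+\sum_j\ba_j\max(\rho,\rho_{ij}).$$
We think of $\rho$ as time, running from the leaves to the root. The velocity along an edge is the sum
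of the vectors $\ba_j$ of the leaves that precede it.

The {\it moment} $\nu_i$ is the value of $\langle\be_i,h(i,\rho)\rangle$ for $\rho\ll0$. An edge with
velocity $\ba$ lies on the line $\langle\ba,\cdot\rangle=\sum k_j\nu_j$, the sum being taken over the
preceding leaves. The tree is {\it exact} if $\nu=\nu^0$. For class $(d,\chi)$, the root of an exact
tree lies on the line $\xi=\xi_0$.

Let $\rho_i$ be the minimum of $\rho_{ij}$ over all $j$ whose kind differs from that of $i$, and put
$P_i=h(i,\rho_i)$. The tree is {\it admissible} if
\begin{equation}\label{eq-adm}
\pm(\xi(P_i)-n_i)>\tfrac14\qquad\text{for each $i$ of kind }(n_i,\pm).
\end{equation}

\begin{lemma}\label{lem-trees}
Consider exact trees of class $(d,\chi)$ that satisfy (\ref{eq-adm}) with $0$ in place of $\frac14$.

(1) Each leaf reaches the corner with $\xi=n_i\pm\frac12$ no later than $P_i$. After this corner,
$\lambda\circ h$ strictly increases.

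(2) One has $\sum k_i\le2d$ and $|n_i-\xi_0|\le d$.

(3) There are finitely many possible images of $h$ and positions of the last vertex. The differences
$\max_{l,l'}\rho_{ll'}-\rho_{ij}$, for $i$ and $j$ of different kinds, are bounded.
\end{lemma}

{\bf Proof.}
Start the path of the $i$-th leaf at $\xi=n_i$, and discard what comes before. For a point moving with
velocity $\ba=(a',a'')$, put $\psi=a''+3\xi a'$. This function vanishes at the starting points, is
additive at the vertices, and grows by $3|a'|\,|\Delta\xi|$ along an edge. Thus $\psi>0$ after the start,
and the velocities do not vanish.

We claim that $d\lambda_n(\ba)\ge0$ at any point where $\lambda_n=\lambda$. This holds at the start, it
propagates along edges because $\lambda$ is convex, and it survives the addition of velocities. So
$\lambda\circ h$ does not decrease. When a path leaves a corner, $d\lambda_n(\ba)$ and
$d\lambda_{n+1}(\ba)$ are non-negative and not both zero. By the same propagation, $\lambda\circ h$
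strictly increases from then on. A path that arrives at a point of $\ell_n$ with
$0<\pm(\xi-n)<\frac12$ has therefore stayed on $\ell_n$. Since $\psi>0$, it has been moving away from
$\xi=n$, so its kind is $(n,\pm)$. This gives (1).

At its corner, the $i$-th leaf contributes $3k_i/2$ to $\psi$. Along any path, $\psi$ grows at least by
$3|\Delta\xi|$. Since $\psi=3d$ on the root, (2) follows.

Since $n^2\equiv n\bmod2$, an edge with velocity $(0,3e)$ has $\xi\in\frac12+\frac1e\Z$, and $e>0$
because $\psi>0$. As $d$ and $\chi$ are coprime, the edges arriving at the last vertex cannot all be
vertical. Hence the last vertex, as well as any point where a path changes direction, is the
intersection of two non-parallel lines from a finite list. The velocities are non-zero integer vectors,
so (3) follows.
\proofend

For a generic $\nu$, there are finitely many trees with moments $\nu$. They are binary, and the two
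velocities $\ba,\bb$ arriving at a vertex $V$ satisfy $m_V=|\langle\ba,\bb\rangle|\ne0$. Indeed, any
failure imposes a linear relation on $\nu$. Choosing a generic $\nu$ close to $\nu^0$, put
$$N(\cA)=\sum_{h\text{ admissible}}\ \prod_V\big(q^{m_V/2}-q^{-m_V/2}\big),\qquad
c_k=\frac{(-1)^{k-1}}{k\,(q^{k/2}-q^{-k/2})}.$$

\begin{proposition}\label{prop-bou}
Summing over the collections of class $(d,\chi)$, taken up to reordering, we have
\begin{equation}\label{eq-bou}
\sum_{\cA}\frac{N(\cA)}{|\Aut\cA|}\prod_ic_{k_i}
=\frac{1}{q^{1/2}-q^{-1/2}}\sum_jb_{2j}(M_{d,\chi})\,q^{(d^2+1)/2-j}.
\end{equation}
\end{proposition}

{\bf Proof.}
We first state Bousseau's theorem. Consider scattering diagrams for the quantum torus Lie algebra. A
ray of direction $\ba$ carries a multiple of $z^\ba$. Two crossing rays $cz^\ba$ and $c'z^\bb$ produce,
to the first order in $c$ and in $c'$, the ray $cc'(q^{m/2}-q^{-m/2})z^{\ba+\bb}$, where
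$m=|\langle\ba,\bb\rangle|$. Take the rays issuing from $(n,-\frac32n^2)$, $n\in\Z$, and carrying
$c_kz^{k\be_n^\pm}$, $k\ge1$. They have a unique consistent completion in the region
$\eta>-\frac32\xi^2$. By \cite[Theorem 0.1]{Bo1}, the total coefficient of $z^{(0,3d)}$ on the line
$\xi=\xi_0$, for $\eta\gg0$, is the right-hand side of (\ref{eq-bou}). (The coordinates in \cite{Bo1}
are $(\xi,\eta/3)$, and we substitute $(uv)^{1/2}=-q^{1/2}$. The relevant class is $(0,d,\chi+2d)$; for
$\eta\gg0$, its moduli space is $M_{d,\chi+2d}\simeq M_{d,\chi}$.)

The rest is the perturbation argument of \cite{GPS,FS}. Regard the coefficients of the initial rays as
independent variables. The collection $\cA$ corresponds to a monomial in them. To find $|\Aut\cA|$ times
the coefficient of this monomial, take the initial rays $\epsilon_iz^{\ba_i}$ with $\epsilon_i^2=0$ and
extract the coefficient of $\epsilon_1\cdots\epsilon_r$. Shorten these rays so that they start at
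$\xi=n_i\pm\frac14$, and shift them to generic moments. The completion is now obtained by adding one ray
at each crossing of two rays with disjoint sets of indices. Its rays involving all the indices correspond
to admissible trees, and their total coefficient is $N(\cA)$.

As the shift tends to zero, we obtain a consistent completion of the shortened rays. By Lemma
\ref{lem-trees}(1), it stays consistent when the initial rays are extended back. By uniqueness, it is the
required completion. The sum in (\ref{eq-bou}) is finite by Lemma \ref{lem-trees}(2).
\proofend

\section{Discs in toric surfaces}\label{sec-toric}

\subsection{Discs and trees}

A {\it toric disc} for a collection $\cA$ is a rational map to $(\C^\times)^2$ of the form
$$g(t)=e^v\prod_j\big((t-t_j)(t-\bar t_j)\big)^{\ba_j},\qquad v\in\R^2,\quad t_j\in\HH\cup\R,$$
where the {\it punctures} $t_j$ of different kinds are distinct. Modulo $G$, toric discs form a manifold
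with corners $\cP$ of dimension $2r$. The point where $g$ meets the toric boundary at $t_i$ has coordinate
$$z_i=e^{\langle\be_i,v\rangle}\prod_j\big((t_i-t_j)(t_i-\bar t_j)\big)^{\langle\be_i,\ba_j\rangle},$$
the factors with zero exponent being omitted. Put $\theta_i=\arg z_i$, and notice that $\theta_i=0$ when
$t_i\in\R$. Taking the arguments in $[0,\pi]$, define
$$\alpha(g)=\sum_{i<j}\langle\ba_i,\ba_j\rangle\Big(\frac{\arg(t_i-\bar t_j)}{\pi}-\frac12\Big).$$
Since $\arg(t_j-\bar t_i)=\pi-\arg(t_i-\bar t_j)$, this bounded function does not depend on the numbering,
and
\begin{equation}\label{eq-alpha}
\alpha\equiv\frac1{2\pi}\sum_ik_i\theta_i\mod\tfrac12\Z .
\end{equation}

Let $T$ be a large parameter. Put
$$\delta(t,t')=\log\big(|t-t'|\,|t-\bar t'|\big),\qquad
\sigma(g)=\max_i\big|\log|z_i|-T\nu_i^0\big| .$$
Then $\Log g(t)=v+\sum_j\ba_j\delta(t,t_j)$.

\begin{lemma}\label{lem-approx}
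There is $\gamma>0$ with the following property. If $T$ is large and $\sigma(g)\le\gamma T$, then there
exists an exact tree $h$ such that $\delta(t_i,t_j)=T\rho_{ij}+O(\sigma+1)$ and
\begin{equation}\label{eq-approx}
\Log g(t)=T\,h\big(i,\delta(t,t_i)/T\big)+O(\sigma+1),
\end{equation}
whenever $t_i$ minimizes $\delta(t,t_i)$. Moreover, for any $i$ and $\rho$, formula (\ref{eq-approx}) holds
along some ray issuing from $t_i$, and along some circle centered at $t_i$ on which
$\delta(t,t_i)=T\rho+O(1)$.
\end{lemma}

We call the latter a {\it circle of level $\rho$}.

\medskip
{\bf Proof.}
Let $t,t',t''\in\HH\cup\R$ and $|t-t'|\ge|t'-t''|$. Then $|t-t''|\le2|t-t'|$ and
$|t-\bar t''|\le2|t-\bar t'|$. Hence $\delta$ satisfies the ultrametric inequality up to $\log4$. Replace
$\delta(t_i,t_j)$ by the minimum, over chains of punctures from $t_i$ to $t_j$, of the largest step. After
division by $T$, we get a flow tree for which (\ref{eq-approx}) holds with error $O(1)$. Its moments are
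$\nu^0+O((\sigma+1)/T)$.

The trees of a given combinatorial type form a closed polyhedral cone on which the moments are linear
(coinciding punctures are treated as one leaf). For small $\gamma$, only cones whose image contains
$\nu^0$ can occur. By Hoffman's bound \cite{Ho}, the distance to the set of solutions of a consistent
system of linear inequalities is at most a constant times the residual. This gives $h$.

By the pigeonhole principle, one can choose the ray and the circle so that, on them, $|t-t'|$ is comparable
to $\max(|t-t_i|,|t_i-t'|)$ for every puncture or conjugate puncture $t'$. Then
$\delta(t,t_j)=\max(\delta(t,t_i),\delta(t_i,t_j))+O(1)$, which is all that (\ref{eq-approx}) requires.
\proofend

Define the points $P_i(g)$ by the same formulas as for a tree, with $v/T$ and $\delta(t_i,t_j)/T$ in place
of $v$ and $\rho_{ij}$. A disc with $\sigma\le\gamma T$ is {\it admissible} if these points satisfy
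(\ref{eq-adm}). In the rest of this section, collections have class $(d,\chi)$, the number $\gamma$ is
small, and $T$ is large.

\begin{lemma}\label{lem-compact}
The admissible discs form an open and closed subset of $\{\sigma\le\gamma T\}$. For any $c>0$, those with
$\alpha\ge c$ form a compact set.
\end{lemma}

{\bf Proof.}
By Lemmas \ref{lem-approx} and \ref{lem-trees}(1), if all the left-hand sides of (\ref{eq-adm}) are at least
$\frac14$, then they exceed $\frac13$. This gives the first claim. Normalize a disc by $\Rea t_1=0$ and
$\max\delta(t_i,t_j)=0$, so that $|t_i-t_j|\le1$. For fixed $T$, Lemma \ref{lem-trees}(3) bounds $v$, and it
bounds $\delta(t_i,t_j)$ from below for punctures of different kinds. A sequence of admissible discs can thus
diverge only if $\Ima t_1\to\infty$. In that case $\arg(t_i-\bar t_j)\to\pi/2$ and $\alpha\to0$.
\proofend

\subsection{Moving the punctures to the boundary}

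Orient $\cP$ by the coordinates $(\Rea t_1,\Ima t_1,\dots,\Rea t_r,\Ima t_r,v)$ and a fixed orientation of
$G$. Put $z_i^0=-e^{T\nu_i^0}$. By (\ref{eq-alpha}), we have $\alpha\in\frac12\Z$ on the fibre $\{z=z^0\}$.
For positive $\kappa\in\frac12\Z$, let $N(\cA,\kappa)$ be the local degree of $z:\cP\to(\C^\times)^r$ along
the set of admissible discs of this fibre that have $\alpha=\kappa$.

\begin{proposition}\label{prop-toric}
Up to a universal sign, $N(\cA,\kappa)$ is the coefficient of $q^\kappa$ in the expansion of
$$N(\cA)\prod_i\frac1{q^{k_i/2}-q^{-k_i/2}}$$
in decreasing powers of $q$.
\end{proposition}

{\bf Proof.}
For $I\subset\{1,\dots,r\}$, let $\cP_I$ be the face where $t_i\in\R$ for $i\in I$. Delete the coordinates
$\Ima t_i$, $i\in I$, in the source. Delete the coordinates $\theta_i$, $i\in I$, from the list
$(\log|z_1|,\theta_1,\dots,\log|z_r|,\theta_r)$ in the target. Let $N_I(\kappa)$ be the corresponding local
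degree on $\cP_I$. We claim that, for $j\notin I$,
\begin{equation}\label{eq-wall}
N_I(\kappa)=-\sum_{n\ge0}N_{I\cup\{j\}}\big(\kappa+k_j(n+\tfrac12)\big).
\end{equation}

Release $\theta_j$, and fix the other target coordinates. After a small generic perturbation of their values,
we get a curve in $\cP_I$ with boundary in $\cP_{I\cup\{j\}}$. (The perturbation shifts all the values of
$\alpha$ below by the same small amount, which we suppress.) On this curve $d\alpha=k_j\,d\theta_j/2\pi$, by
(\ref{eq-alpha}). Keep the admissible components on which
$\theta_j\equiv\pi+2\pi(\alpha-\kappa)/k_j\bmod2\pi$, and take their part where $\alpha\ge\kappa$. This part
is compact by Lemma \ref{lem-compact}.

Its end points with $\alpha=\kappa$ are the points counted by $N_I(\kappa)$. The other end points have
$t_j\in\R$, hence $\theta_j=0$, and they are exactly the points counted on the right of (\ref{eq-wall}). The
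coordinates $\Ima t_j$ and $\theta_j$ occupy the same position in the two lists. So the curve can be oriented
in such a way that the points of the first set are counted with the sign of $d\alpha$, and those of the second
set with the sign of $d\Ima t_j$. In both cases the sign is $+1$ at the initial point of an arc and $-1$ at
its final point. This proves (\ref{eq-wall}).

It remains to compute $N_I$ when all the punctures are real. Here
$\alpha=\frac12\sum_{t_i<t_j}\langle\ba_i,\ba_j\rangle$ is locally constant. By Lemma \ref{lem-compact}, we can
replace the target point $T\nu^0$ by $T\nu$, where $\nu$ is the generic vector used to define $N(\cA)$. As in
Lemma \ref{lem-approx}, every solution is close to an admissible tree with moments $\nu$. The order of the
punctures on $\R$ makes this tree planar: it distinguishes the left and the right velocities $\ba_V,\bb_V$
arriving at each vertex. We have $\alpha=\frac12\sum_V\langle\ba_V,\bb_V\rangle$.

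For a planar tree, the gaps between consecutive punctures correspond to the vertices. Use $v$ and the
logarithms of the gaps as coordinates. Where all the edges are long, the map $(\log|z_i|)$ is $C^1$-close to
the linear moment map of the tree. The latter is invertible, since $m_V\ne0$. Thus each planar tree gives
exactly one solution, and the sign of the Jacobian can be computed anywhere in that region.

Let $r>2$, and let two leaves with $t_1<t_2$ meet at a vertex. Make $w=t_2-t_1$ tend to zero. The functions
$k_1\log|z_1|+k_2\log|z_2|$ and $k_j\log|z_j|$, $j>2$, extend smoothly to $w=0$. There they become the analogous
functions for the vectors $\ba_1+\ba_2,\ba_3,\dots,\ba_r$. The function $k_2\log|z_2|$ equals
$2\langle\ba_2,\ba_1\rangle\log w$ plus a smooth term. Hence, removing the vertex multiplies the sign by
$-\operatorname{sign}\langle\ba_1,\ba_2\rangle$. For $r=2$, we may fix $t_1<t_2$, and the Jacobian with respect
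to $v$ is $\langle\ba_1,\ba_2\rangle$. So the sign of a solution is
$(-1)^r\prod_V\operatorname{sign}\langle\ba_V,\bb_V\rangle$, up to a universal factor.

The sum of these signs times $q^\alpha$ over all the planar trees is $(-1)^rN(\cA)$. Applying (\ref{eq-wall})
$r$ times, we obtain the statement.
\proofend

\subsection{Multiple points on the boundary}

A {\it type} $m$ is an unordered collection all of whose weights equal $1$; it is given by the numbers
$m_n^\pm$ of indices of each kind. A disc of type $m$ with punctures in $\HH$ is determined by $v$ and by the
monic polynomials $Q_n^\pm$ whose roots are the punctures of kind $(n,\pm)$.

Fix a kind, with vector $\be$. Let $Z(t)$ be the value at $g(t)$ of the character $\langle\be,\cdot\rangle$,
minus the number $z_i^0$ of this kind. The function $Z$ is holomorphic near the roots of $Q_n^\pm$. Its
remainders modulo $Q_n^\pm$, for all the kinds, form a map $\Rem$ to $\C^r$. Let $R(m,\kappa)$ be the local
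degree of $\Rem$ along the set of its admissible zeros with $\alpha=\kappa>0$.

\begin{lemma}\label{lem-fat}
Summing over the collections that have total weight $m_n^\pm$ in each kind, taken up to reordering, we have
$$R(m,\kappa)=\sum_{\cA}\frac{N(\cA,\kappa)}{|\Aut\cA|}\prod_i\frac{(-1)^{k_i-1}}{k_i}.$$
\end{lemma}

{\bf Proof.}
Numbering the punctures multiplies the degree by $\prod m_n^\pm!$. For the punctures $t_1,\dots,t_l$ of one
kind, the equations become the divided differences $Z[t_1,\dots,t_j]=0$, $j=1,\dots,l$. Modulo the first $j-1$
of them,
$$Z(t_j)=Z[t_1,\dots,t_j]\prod_{i<j}(t_j-t_i).$$
The degree is additive with respect to a factorization of one complex equation. So the $j$-th equation can be
replaced by $Z(t_j)=0$ at the cost of subtracting the degrees of the systems where it is replaced by
$t_j=t_i$, $i<j$. Do this for $j=l,\dots,2$. All the zero sets that occur lie in $\{z=z^0\}$ and so are compact.

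The resulting systems are indexed by increasing forests on $\{1,\dots,l\}$. The equations $t_j=t_i$ cut out,
transversally and with the complex orientation, the space of discs in which each tree of the forest has become
one puncture, whose weight is the number of vertices of the tree. There are $(k-1)!$ increasing trees on $k$
given vertices, and each comes with the sign $(-1)^{k-1}$. The formula follows.
\proofend

\section{Degeneration of the cubic}\label{sec-deg}

\subsection{A family of open surfaces}

From each admissible exact tree of class $(d,\chi)$, remove the initial parts $\pm(\xi-n_i)<0.4$ of the paths
of the leaves. Let $\Gamma$ be the union of the images of what is left. By Lemma \ref{lem-trees}, there is
$\beta\in(0,0.1)$ such that
\begin{equation}\label{eq-gamma}
\lambda\ge0\ \text{ on }\Gamma,\qquad
\lambda\ge3\beta\ \text{ on }\Gamma\cap\{\operatorname{dist}(\xi,\Z)\le\tfrac13\}.
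\end{equation}
Let $s$ be small, $T=\log(1/s)$, and $\tau\in[0,1]$. The symbol $o(1)$ refers to $s\to0$. It is uniform in
$\tau$, in the curves considered, and in $n$ from a bounded range. The indices of the coordinates $X_n$ are
taken modulo $3$.

For $n\in\Z$, let $V_n$ be a copy of the domain
$$\{|X_{n+2}|<s^{3/4}\max(|X_n|,|X_{n+1}|)\}\subset\PP^2,$$
equipped with the form $U=X_0X_1X_2/s-X_n^3-X_{n+1}^3-\tau X_{n+2}^3$. On $V_n$, the functions
$a=X_{n+1}/X_n$, $c=X_{n+2}/X_n$ and $u=U/X_n^3$ satisfy
\begin{equation}\label{eq-chart}
ac=s(1+u+a^3+\tau c^3).
\end{equation}
Let $A_n$ be a copy of the surface
$$\{(a,b,u):\ ab=s(1+\tau(u+a^3+b^3)),\quad|a|,|b|<s^{1/5},\quad|u|<s^\beta\}.$$
Glue the part $\{|a|<s^{1/5},\,|u|<s^\beta\}$ of $V_n$ to $A_n$ by identifying the points with the same
$(a,u)$. On this part $|a|>s^{1/4}/2$, and both $b$ and $c$ are determined by $(a,u)$ and close to $s/a$.
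Symmetrically, glue $V_{n-1}$ to $A_n$ by $(b,u)=(X_{n-1}/X_n,U/X_n^3)$.

The gluing regions are disjoint, and the graphs of the gluings are closed. We obtain a smooth family of
Hausdorff complex surfaces $S_\tau$ with real structures, containing the smooth curves $D=\{u=0\}$. For
$\tau=1$, all the pieces are domains in $\PP^2$, which gives a local biholomorphism $(S_1,D)\to(\PP^2,E_s)$.

On $A_n\cup V_n\cup A_{n+1}$, there are meromorphic functions $x,y$, defined on $V_n$ by
$$a=s^{n+1/2}x,\qquad u=s^{-3n^2/2}x^{-3n}y^{-1}.$$
With $(\xi,\eta)=\Log(x,y)/T$, we have $|a|=s^{n+1/2-\xi}$ and $|u|=s^{\lambda_n}$. On $A_n$, the two pairs
$(x,y)$ differ by powers of $ab/s=1+o(1)$, and they coincide if $\tau=0$. Let $L$ be the set of real points with
$0<x,y<\infty$. Its closure is a strip along $D$, so Section \ref{sec-mult} applies to $(S_\tau,D,L)$.

The {\it punctures} of an inscribed curve $f$ of kind $(n,+)$, respectively $(n+1,-)$, are the points of $\HH$
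sent to $V_n\cap\{X_{n+1}=0\}$, respectively $V_n\cap\{X_n=0\}$, taken with multiplicities. Their numbers form
the {\it type} of $f$. Let $\cM$ be the finite set of types with at most $3d$ punctures, all of which satisfy
$|n-\xi_0|\le6d+2$.

The holomorphic differential of $E_s$ is proportional to $(1+o(1))\,dx/x$. Hence $p_{\chi/d}$ has a lift
$\tilde p\in S_1$ with $\xi(\tilde p)=\xi_0+o(1)$.

\begin{lemma}\label{lem-lift}
For small $s$, every inscribed curve of degree $2d$ in $\PP^2$ with $f(\infty)=p_{\chi/d}$ has a unique lift to
$S_1$ that sends $\infty$ to $\tilde p$. The lift has at most $3d$ punctures, all with $|n-\xi_0|\le6d+2$.
\end{lemma}

{\bf Proof.}
The curve is given by polynomials $X_i(t)$ of degree $2d$ such that
$$X_0X_1X_2=s(1+X_0^3+X_1^3+X_2^3).$$
Put $M=\max|X_i|$. If a polynomial of degree $2d$ has no zeros in a disc, then its modulus there is at most
$4^d$ times its modulus at the center. The $X_i$ have no zeros where $M<\frac12$. Considering maximal discs in
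this set, we see that $M\ge4^{-d}/2$ everywhere.

Let $M(t_0)<4^{-d}s^{-\beta}$. Take the maximal disc centered at $t_0$ in which $M<s^{-\beta}$, and let $M_i$ be
the supremum of $|X_i|$ on it. For polynomials of bounded degree, the product of the suprema is comparable to
the supremum of the product. So $M_0M_1M_2=O(s^{1-3\beta})$. The largest $M_i$ equals $s^{-\beta}$, and the
corresponding polynomial has a zero in the disc. Hence the second largest is at least $4^{-d}/2$, and the
smallest is $O(s^{1-2\beta})$. Thus $f(t_0)\in V_n$, where $n+2$ is the index of the smallest one. Since the
$M_i$ are continuous in $t_0$, the residue $n\bmod3$ is locally constant.

Let $S_1/3\Z$ be the quotient by the shift $n\mapsto n+3$. We have lifted $f$ to this quotient over
$\{M<4^{-d}s^{-\beta}\}$. By (\ref{eq-chart}), the map $S_1/3\Z\to\PP^2$ is bijective over the domain
$\{|U|<s^\beta\max|X_i|^3\}$. This gives a compatible lift over $\{M>s^{-\beta/3}\}\cup\{\infty\}$. The two open
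sets cover $\PP^1$, which is simply connected, so $f$ lifts to $S_1$. The punctures are among the zeros of the
$X_i$ in $\HH$. Each of the three functions $X_{n+1}/X_n$ has degree at most $2d$, so the lift crosses at most
$6d$ of the pieces $A_n$.
\proofend

\subsection{Comparison with toric discs}

\begin{lemma}\label{lem-cousin}
Fix the numbers $m_n^\pm$ of punctures. For small $s$, for any curve $f$ inscribed in $S_\tau$ with these
numbers, there is a toric disc $g$ with the same punctures such that $g=(1+o(1))\cdot(x,y)\circ f$ in every
chart. In particular, $z_i(g)=(1+o(1))z_i^0$.
\end{lemma}

{\bf Proof.}
The set $\{s^{2/3}\le|a|\le s^{1/3}\}\subset A_n$ is closed in $S_\tau$. So its preimage under $f$ is a branched
covering of an annulus, of some degree $r_n$. The argument principle for $x$ gives
$r_{n+1}-r_n=2(m_n^+-m_{n+1}^-)$. Since $r_n=0$ for large $|n|$, all the $r_n$ are determined by the $m_n^\pm$.
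The coverings are planar, so the number of branch points is bounded. We can therefore find in each $A_n$ a
smaller annulus with no branch points, whose modulus tends to infinity as $s\to0$. The preimages form a bounded
number of disjoint annuli of large modulus in $\PP^1$.

On each of these annuli, the logarithm of the ratio of the two functions $x\circ f$ is holomorphic and $o(1)$.
An annulus of large modulus contains a round one of large modulus. The Laurent expansion on the latter writes
our function as a difference of two functions, each holomorphic and $o(1)$ on the union of the annulus with one
of its sides. Summing these corrections and averaging them under conjugation, we turn $x\circ f$ into a real
rational function. Do the same with $y\circ f$.

At a puncture of kind $(n,+)$ we have $a=0$, so $u=-1+o(1)$ by (\ref{eq-chart}). Hence $(x,y)$ has order
$\be_n^+$ there, and $x^{3n}y=-(1+o(1))s^{-3n^2/2}$. The other kind is symmetric. The only other zeros and poles
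are the conjugate ones and the pole of $y$ at $\infty$.
\proofend

By (\ref{eq-alpha}), the number $\alpha(g)$ is within $o(1)$ of a half-integer, which we denote by $\kappa(f)$.
It depends only on the punctures, and so it is locally constant in $(\tau,f)$.

The identity $\sum\log|z_i|=\langle(0,3d),v\rangle$ shows that $\xi(f(\infty))=-\sum\nu_i^0/3d+o(1)$. Together
with Lemmas \ref{lem-torsion} and \ref{lem-lift}, this gives, for small $s$, a bijection
\begin{equation}\label{eq-bij}
\left\{\begin{array}{c}\text{inscribed curves in }\PP^2\\ \text{of degree $2d$ through }p_{\chi/d}\end{array}\right\}
\longleftrightarrow
\left\{\begin{array}{c}\text{inscribed curves in $S_1$ whose type}\\ \text{is in $\cM$ and has class }(d,\chi)\end{array}\right\}.
\end{equation}
It preserves the multiplicities, because $S_1\to\PP^2$ is a local biholomorphism. For $m\in\cM$ of class
$(d,\chi)$ and $\kappa>0$, let $Z_\tau(m,\kappa)$ be the set of curves inscribed in $S_\tau$ that have type $m$
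and $\kappa(f)=\kappa$.

\begin{proposition}\label{prop-compact}
For small $s$, the disc $g$ associated with any $f\in Z_\tau(m,\kappa)$ is admissible, and the union of the sets
$Z_\tau(m,\kappa)$, $\tau\in[0,1]$, is compact.
\end{proposition}

{\bf Proof.}
Let $h$ be the exact tree given by Lemma \ref{lem-approx}; the error in (\ref{eq-approx}) is $O(1)$. Define
$\Lambda=\lambda_n$ on $A_n$ and $\Lambda=\max(\lambda_n,\lambda_{n+1})$ on $V_n$. This is a continuous
plurisubharmonic function on $S_\tau\setminus D$. It exceeds $\beta$ on every $A_n$, so a connected set on which
$\Lambda\le\beta$ lies in a single $V_n$.

{\it Admissibility.} Let $t_i$ have kind $(n,+)$, the other case being symmetric. We use the following
observation. Suppose that $\max(\lambda_n,\lambda_{n+1})\le\beta/2$ along the path of the $i$-th leaf up to time
$\rho$. Following the ray of Lemma \ref{lem-approx} from $t_i$ and then the circle of level $\rho$, we see that
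$f$ sends this circle to $V_n\cap\{\Lambda<\beta\}$. By the maximum principle, it sends the enclosed disc there
too.

Assume that $\xi(P_i)<n+\frac12$. Then the observation applies with $\rho=\rho_i+\beta'$ for a small constant
$\beta'>0$. Hence all the leaves preceding $P_i$ have kind $(n,+)$ or $(n+1,-)$, and both kinds occur. Their
earliest meeting takes place at the corner $\ell_n\cap\ell_{n+1}$. After it, $\lambda_n$ strictly increases,
because $d\lambda_n(\be_n^+)=0$ and $d\lambda_n(\be_{n+1}^-)=3$. This contradicts $P_i\in\ell_n$. So $h$ and $g$
are admissible.

{\it Caps.} Apply the observation at the time when the leaf has $\xi=n+0.45$. We call the resulting disc, and its
conjugate, a {\it cap}. It contains no punctures of other kinds, so $c\circ f$ is holomorphic in it. By
(\ref{eq-chart}), we have $|c|\le s^{0.9}$ on its boundary, and hence inside. Outside the caps, $\Log g/T$ is
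within $o(1)$ of $\Gamma$.

{\it The image stays in a compact set.} We claim that $f(\PP^1)$ lies in the union $K$ of the sets
$$\{|X_{n+2}|\le s^{0.77}\max(|X_n|,|X_{n+1}|)\}\subset V_n,\qquad
\{|a|,|b|\le s^{0.21},\ |u|\le s^{2\beta}\}\subset A_n,$$
where $n$ runs over a finite range determined by $m$. This is clear for the caps. Let $t$ lie outside them, so
that (\ref{eq-gamma}) applies.

If $f(t)\in A_n$, then $|u|\le s^{2\beta}$. Either $f(t)$ lies in the second set, or, say, $|a|>s^{0.21}$. In the
latter case $f(t)\in V_n$ and $|c|\le2s^{0.79}$.

Now let $f(t)\in V_n\setminus(A_n\cup A_{n+1})$, and assume by symmetry that $|a|\le1$. If $|a|\ge s^{0.2}$, then
$|u|\le s^{-o(1)}$ and $|c|\le s^{0.8-o(1)}$. The case $s^{0.3}\le|a|<s^{0.2}$ does not occur, since
(\ref{eq-gamma}) would put $f(t)$ in $A_n$. If $|a|<s^{0.3}$, take the component of
$f^{-1}(V_n\cap\{|a|<s^{0.3}\})$ that contains $t$. There $u=-1+o(1)$ by (\ref{eq-chart}). The boundary points of
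the component thus have $\xi=n+0.2$ and $\lambda=o(1)$, so they lie in caps by (\ref{eq-gamma}). The maximum
principle gives $|c|\le s^{0.9}$ at $t$. The claim is proved.

{\it Convergence.} Fix $s$ and take a sequence $(\tau_l,f_l)$. By Lemma \ref{lem-compact}, after
reparametrization and passage to a subsequence, the $\tau_l$ and the discs $g_l$ converge. Near any point of
$\PP^1$, the functions $a,u$ of the relevant chart (or their symmetric counterparts) are then uniformly bounded,
being monomials in $g_l$ up to factors close to $1$. Since the images lie in $K$, the $f_l$ form a normal family.
A limit is still within a factor close to $1$ of $\lim g_l$. So it is an inscribed curve with the same $m$ and
$\kappa$.
\proofend

\begin{lemma}\label{lem-zero}
For small $s$, one has $W(Z_0(m,\kappa))=R(m,\kappa)$, up to a universal sign.
\end{lemma}

{\bf Proof.}
Let $Y'$ be the toric surface whose fan consists of the ray of $(0,-1)$, which gives $D$, and the rays of
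$\be_n^\pm$ for the relevant $n$. Blow up the point $x^{3n}y=-s^{-3n^2/2}$ on the divisor of each $\be_n^\pm$, and
remove the strict transforms of these divisors. Call the result $Y$. For $\tau=0$, equation (\ref{eq-chart}) is a
chart of this blow-up. So $(x,y)$ defines a local biholomorphism from the relevant part of $S_0$ to $Y$, injective
on $D$. The curves of type $m$ inscribed in $Y$ are the zeros of $\Rem$.

By Proposition \ref{prop-compact}, the curves that come from $S_0$ are admissible. Conversely, let $g$ be an
admissible zero of $\Rem$. The function $s(1+u+a^3)/a$ is holomorphic in a cap of kind $(n,+)$ and at most
$s^{0.9}$ on its boundary, so the cap lifts to $V_n$. Caps of the other kind are symmetric. Consider next the
points $t$ which, in (\ref{eq-approx}), correspond to the part of the tree retained in the definition of $\Gamma$.
By (\ref{eq-gamma}), they lift to $A_n$ if $|\xi-n|<0.29$, and to $V_n$ if $|\xi-n-\frac12|<0.22$. These lifts
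agree on overlaps and cover $\PP^1$. So $Z_0(m,\kappa)$ is the set of zeros counted by $R(m,\kappa)$.

To compare the multiplicities, choose a finite-dimensional space $F$ of inhomogeneous terms for $\bar\partial$
that makes the linearized operators for $Y$ surjective along $Z_0(m,\kappa)$. By unique continuation, the terms
can be supported away from the punctures and from $\infty$. The nearby solutions of the perturbed equations in
$Y'$ form a manifold $\mathcal N'$ with a projection $\pi:\mathcal N'\to F$. The bundle $g^*T_{Y'}(-\log D)$
contains a trivial bundle of rank two, so $\pi$ is a submersion. Its zero fibre consists of toric discs.

The perturbed maps are holomorphic near the punctures, so $\Rem$ extends to $\mathcal N'$. Its zero set is the
manifold $\mathcal N$ of solutions of the perturbed equations in $Y$, and $\ker d\Rem=T\mathcal N$. Counting
dimensions, we see that $\Rem$ is a submersion along $\mathcal N$. Thus, the degree of $\pi$ on $\mathcal N$, which
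is $W(Z_0(m,\kappa))$, and the degree of $\Rem$ on $\pi^{-1}(0)$ both equal the degree of $(\pi,\Rem)$ on
$\mathcal N'$. The orientations agree up to a universal sign. Indeed, on $\overline\HH$ the bundles for $Y$ and
$Y'$ differ from the trivial one only by modifications at interior points, and these contribute complex vector
spaces to the index.
\proofend

\subsection{Computation of the quantum index}

\begin{lemma}\label{lem-qi}
For small $s$, the curves in (\ref{eq-bij}) satisfy $\QI(f)=\pm4\kappa(f)$, where the sign depends only on the
choice of $E_+$.
\end{lemma}

{\bf Proof.}
The signs below depend only on conventions. For a toric disc $g$ with punctures in $\HH$, let $\deg_g$ be the local
degree of $\Arg g:\HH\setminus\{t_i\}\to(\R/2\pi\Z)^2$, viewed as a function on the torus. It jumps by $1$ across
each circle $\langle\be_i,\cdot\rangle=\theta_i$, and by $3d$ across the circle $\arg x=0$. Hence $\deg_g$ is the
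sum of its mean value and of sawtooth functions with zero mean, one for each of these circles.

The mean value is $\pm\alpha(g)$. Indeed, put $\varphi_j=\arg((t-t_j)(t-\bar t_j))$. The mean value equals
$\sum_{i<j}\langle\ba_i,\ba_j\rangle I_{ij}$, where $I_{ij}=(2\pi)^{-2}\int_\HH d\varphi_i\wedge d\varphi_j$. Apply
the sawtooth decomposition to the map $(\varphi_i,\varphi_j)$, whose degree is an integer. We find that, modulo $\Z$,
$$\pm I_{ij}\equiv\frac{\varphi_j(t_i)-\varphi_i(t_j)}{2\pi}-\frac12\equiv\frac{\arg(t_i-\bar t_j)}{\pi}-\frac12 .$$
The two extreme terms are continuous and antisymmetric on the connected space of pairs $t_i\ne t_j$. So they are
equal.

Now let $f$ be inscribed in $S_1$, and let $g$ be its toric disc. Patch the maps $(x,1/y)$ by a real partition of
unity. We obtain a map $\Phi$ to $\C^\times\times\C$, defined away from the curves $x=0,\infty$, which is a local
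diffeomorphism near $D\cup\overline L$. Since $\overline L$ is contractible, $\AR(f)$ can be constructed in $S_1$.
The preimage of $E_+-\Delta$ in $S_1$ is the preimage under $\Phi$ of the chain formed by a half-plane in
$\C^\times\times\{0\}$ and by $\R_{>0}\times\R_{\ge0}$.

Rotate the second piece, together with the adjacent edge of the half-plane, by a small fixed angle $\vartheta$ in the
coordinate $x$. The intersection number with $\Phi(\AR(f))$ does not change: near a puncture $\arg(x^{3n}y)$ is close
to $\pi$, so no intersections escape to infinity. After the rotation, the intersection points are the points of $\HH$
where $\Arg(x,y)=(\vartheta,0)$. By Lemma \ref{lem-cousin},
$$(E_+-\Delta)\circ\AR(f)=\pm\deg_g(\vartheta,0).$$
A sawtooth function vanishes half a period away from its jump, and $\theta_i=\pi+o(1)$. So the right-hand side is
$\pm\alpha(g)\pm\frac{3d}2+O(\vartheta)+o(1)$. By (\ref{eq-qi}), the number $\QI(f)/4\mp\kappa(f)$ depends only on $d$.
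It changes sign under $f(t)\mapsto f(-t)$, so it vanishes.
\proofend

\subsection{Proofs of Theorem \ref{th-main} and Corollary \ref{cor-main}}

The first assertion of the theorem is contained in Proposition \ref{prop-inv}, which also allows us to take $s$ small.
Replacing the form $\langle\cdot,\cdot\rangle$ by its opposite replaces $z_i$ by $z_i^{-1}$ and $\alpha$ by $-\alpha$.
It does not affect $N(\cA)$ or any of the above arguments. So we can prescribe the sign in Lemma \ref{lem-qi}. Take
first the sign plus.

Let $\kappa=d^2/2-i>0$. By (\ref{eq-bij}), Proposition \ref{prop-compact} and Lemma \ref{lem-zero},
$$W_{d,\chi}(4\kappa)=\sum_mW(Z_1(m,\kappa))=\sum_mW(Z_0(m,\kappa))=\pm\sum_mR(m,\kappa),$$
where $m\in\cM$ runs over the types of class $(d,\chi)$. By Lemma \ref{lem-trees}(2), these types account for all the
collections with $N(\cA)\ne0$. Lemma \ref{lem-fat} and Proposition \ref{prop-toric} identify the last sum, up to sign,
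with the coefficient of $q^\kappa$ in the left-hand side of (\ref{eq-bou}), expanded in decreasing powers of $q$. The
right-hand side of (\ref{eq-bou}) expands as
$$q^{d^2/2}\,(1+q^{-1}+q^{-2}+\cdots)\sum_jb_{2j}(M_{d,\chi})\,q^{-j}.$$
Hence $W_{d,\chi}(2d^2-4i)=\pm\sum_{j\le i}b_{2j}(M_{d,\chi})$, with a sign independent of $d$, $\chi$ and $i$.

To find the sign, take $d=1$ and $i=0$. The count is non-zero, so the unique conic that cuts out $6p_0$ on $E$ is
inscribed. Its orientation with $\eps=1$ has $\Rot=1$, so $W=1$ by (\ref{eq-sign}). It has $\QI=-1+3=2$ by
\cite[Proposition 3.4]{IS2}. Thus the sign is plus. The other choice in Lemma \ref{lem-qi} gives the formula for
negative indices; there the sign is fixed by the oppositely oriented conic, which has $W=-1$. The theorem is proved.

The first part of the corollary holds because $b_0=1$. For the second part, the theorem and Poincar\'e duality give all
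the Betti numbers except the middle one (for odd $d$) or the two equal middle ones (for even $d$). At the last vertex of
any tree, $m_V$ is divisible by $3d$, whereas $k_i\le2d$. So (\ref{eq-bou}) vanishes at $q=e^{2\pi\sqrt{-1}/3d}$. Since
$1+q\ne0$ there, this determines the missing number.
\proofend

\end{document}
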